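\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\MM}{\mathbb M}
\newcommand{\ff}{\mathbf f}
\newcommand{\q}{\mathbf q}
\newcommand{\m}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}

\title{\bf Local limits and enumeration of high genus maps with arbitrary face degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that uniform maps with prescribed genus and face degrees converge locally to an explicit infinite map whenever the number of vertices is proportional to the number of edges. Odd degrees are allowed, and the faces may become infinite in the limit. We also count these maps up to subexponential factors, which proves a conjecture of Budzinski and Louf.
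\end{abstract}

\section{Introduction}

The local limit of uniform maps whose genus is proportional to their size was first found for maps with one face~\cite{ACCR}. Budzinski and Louf then treated triangulations~\cite{BL21}, where the limits are the hyperbolic triangulations of Curien~\cite{Cur}, and bipartite maps with prescribed face degrees under a moment condition~\cite{BL22}. Budzinski~\cite{B24} removed this condition. More recently, Lions~\cite{Lions} handled triangulations with boundaries of sublinear total length. To our knowledge, the most general result on face degrees is that of~\cite{B24}. It has two restrictions: the maps are bipartite, and the root face stays finite in the limit. We remove both.

Let $\ff=(f_j)_{j\ge1}$ be a finitely supported sequence of nonnegative integers. We consider two models. In the \emph{general} one, $\beta_g(\ff)$ is the number of rooted maps of genus $g$ with $f_j$ faces of degree $j$ for every $j$, and we set $\kappa=1$. In the \emph{bipartite} one, only bipartite maps are counted (so $f_j=0$ for odd $j$), and we set $\kappa=\frac12$. In both, $M_{\ff,g}$ is uniform among the maps counted by $\beta_g(\ff)$.

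We index sequences $(\ff^n,g_n)$ by the number of edges $n=\frac12\sum_j jf^n_j$, which ranges over an infinite set of integers. We assume that
\begin{equation}\label{eq:hyp}
\frac{jf^n_j}{2n}\to\mu_j\quad\text{for all }j\ge1,\qquad \frac{g_n}{n}\to\theta .
\end{equation}
Any sequence has a subsequence of this kind. Put
\[
\mu_\infty=1-\sum_{j\ge1}\mu_j,\qquad \alpha_j=\frac{2\mu_j}{j},\qquad a=\sum_{j\ge1}\alpha_j,\qquad \rho=1-a-2\theta .
\]
Then $\mu$ is the limit law of the root face degree, and by Euler's formula there are $\rho n+o(n)$ vertices.

The limit is described by two numbers $S\ge0$ and $R>0$ with $b:=S+2\sqrt R\le1$. Write
\[
u_{i,k}=[z^k]\big(S+\sqrt R(z+z^{-1})\big)^i,\qquad u_i=u_{i,0},\qquad \bar u_i=\sqrt R\,u_{i,1},\qquad c_p=\sum_{0\le i<p}u_i ,
\]
and define $\lambda,\Delta\ge0$ by $1-S=2\sqrt R\cosh\lambda$ and $\Delta=2\sqrt R\sinh\lambda$. The face and vertex weights are
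\begin{equation}\label{eq:weights}
q_j=\mu_j\frac{c_2}{c_j},\qquad t=\frac{\rho\, c_2\Delta}{4\lambda},
\end{equation}
where $\Delta/\lambda$ means $2\sqrt R$ if $\lambda=0$. We require that
\begin{equation}\label{eq:system}
S=\sum_{j\ge1}q_ju_{j-1},\qquad R=t+\sum_{j\ge1}q_j\bar u_{j-1}.
\end{equation}
We will see that for $\rho,\theta>0$, the system \eqref{eq:weights}--\eqref{eq:system} has a unique solution with $b<1$. As $\theta\downarrow0$ with $\mu$ fixed, it tends to a solution with $b=1$, which is the one we use for $\theta=0$. Simple patterns, which are the regions revealed by a peeling exploration, are defined in Section~\ref{sec:notation}.

\begin{thm}\label{thm:main}
Assume \eqref{eq:hyp} and $\rho>0$. In both models, $M_{\ff^n,g_n}$ converges in distribution for the local topology to the same infinite planar map $\MM_{\mu,\theta}$, whose vertices have finite degrees. Its law is characterized as follows. If $\m$ is a simple pattern with $v$ inner vertices and $w(\m)=t^v\prod_f q_{\deg f}$, where $f$ ranges over the finite faces of $\m$, then
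\begin{equation}\label{eq:law}
\P(\m\subset\MM_{\mu,\theta})=w(\m)\times
\begin{cases}
c_p/c_2&\text{if $\m$ is finite with a hole of perimeter $p$,}\\
\mu_\infty(\mu_\infty c_2\Delta)^{k-1}&\text{if $\m$ has $k\ge1$ infinite faces.}
\end{cases}
\end{equation}
\end{thm}

The assumption $\rho>0$ cannot be dropped, since for $\rho=0$ the degree of the root vertex tends to infinity in probability. The convergence theorem of~\cite{B24} is the bipartite model with $\mu_\infty=0$. Even in that case, the explicit relation between $\theta$ and the weights is new. The cases $\mu_3=1$ and $\mu_\infty=1$ contain the local limits of~\cite{BL21} and~\cite{ACCR}. When $\mu_\infty,\theta>0$, the limit has infinitely many infinite faces. Such limits were predicted in~\cite{BL22} and, for a related model with simple boundaries, in~\cite{Lions}.

\paragraph{Quenched local convergence.}
In~\cite{B24}, pattern frequencies are shown to converge in probability. We obtain an exponential rate. Let $\Lambda_n$ be the empirical measure of the $2n$ rerootings of $M_{\ff^n,g_n}$.

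\begin{thm}\label{thm:quenched}
Under the same assumptions, for every weak neighbourhood $\mathcal U$ of the law of $\MM_{\mu,\theta}$, there is $c>0$ such that $\P(\Lambda_n\notin\mathcal U)\le e^{-cn}$ for $n$ large enough.
\end{thm}

\paragraph{Asymptotic enumeration.}
Both theorems rest on the following estimate, in which sums range over the finite $j$ with $\mu_j>0$.

\begin{thm}\label{thm:count}
Assume \eqref{eq:hyp} and $\rho>0$. Then $\beta_{g_n}(\ff^n)=n^{2g_n}e^{\varphi n+o(n)}$, where
\[
\varphi=-\sum_j\alpha_j\log q_j-\rho\log t+2\theta\log\frac{2\kappa}{e\,c_2\Delta}
\]
and the last term is $0$ if $\theta=0$. In the bipartite model, the estimate also holds for $\rho=0$ (if the maps exist), with $\varphi=-\sum_j\alpha_j\log\mu_j-2\theta$.
\end{thm}

This proves the conjecture stated in the introduction of~\cite{BL22}, which asks for the existence of $\varphi$ for bipartite maps with $\mu_\infty=0$ and $\sum_j j\mu_j<\infty$. For triangulations, the estimate is in~\cite{BL21}.

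\paragraph{Sketch of the proof.}
In~\cite{BL21}, enumeration is deduced from local convergence. We go in the opposite direction, and use no result of~\cite{BL21,BL22,B24}. We first count maps by running the lazy peeling of Budd~\cite{Budd} until the whole map is explored (Section~\ref{sec:count}). The upper bound comes from a supersolution of the peeling recursion, in a spirit close to~\cite{EFLW}. It involves an integral $A$, which is the instanton action expected in physics to govern large genus asymptotics~\cite{MSW}.

The upper bound holds for all face degrees at once, and the lower bound shows that it is sharp for $\ff^n$. Hence exchanging a linear number of small patterns cannot increase the total weight at the exponential scale. This forces a spatial Markov property with the deterministic weights \eqref{eq:weights} (Section~\ref{sec:markov}). Finally, we rule out short noncontractible cycles and solve the peeling equations (Section~\ref{sec:ident}). The idea of excluding handles by cutting linearly many of them is due to Lions~\cite{Lions}.

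\section{Notation}\label{sec:notation}

\paragraph{Maps.}
A \emph{map} is a connected, orientable gluing of countably many polygons along their sides, which we call \emph{darts}. One dart is the root. A polygon may be infinite, with darts indexed by $\mathbb Z$. If $\phi$ sends a dart to the next one in its polygon and $\iota$ sends it to the dart it is glued to, then faces are orbits of $\phi$ and vertices are orbits of $\phi\iota$.

The \emph{dart graph} $G(M)$ has the darts as vertices, and edges $\{d,\phi d\}$ and $\{d,\iota d\}$. It is a cubic map on the same surface as $M$, with one face for each face and each vertex of $M$. Two maps are close for the \emph{local topology} if $\phi$ and $\iota$ agree on a large ball of the dart graph around the root. The space of maps is compact. If the limit has finite vertex degrees, this convergence implies that of balls for the graph distance. If its faces are finite too, it implies convergence in the sense of~\cite{B24}.

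\paragraph{Patterns.}
A \emph{pattern} is a rooted, connected gluing of finitely many polygons along finitely many pairs of darts. The other darts are \emph{free}. They form cycles or bi-infinite lines called \emph{holes}, and the \emph{perimeter} of a hole is its number of darts. A vertex is \emph{inner} if it is not on a hole. We write $\m\subset M$ if the darts of $\m$ inject into those of $M$, respecting the root, $\phi$ and the gluings of $\m$.

A \emph{disk} of perimeter $\ell$ is a finite planar map whose root face, called external, has degree $\ell$. For $\ell=0$ it is a single vertex. The weight $w$ of a disk is the product of $t$ over its vertices and of $q_{\deg f}$ over its internal faces. A \emph{move} $o$ at a free dart $d$ is one of the following operations.
\begin{itemize}
\item Glue a new polygon of finite degree $j$ to $d$. We set $w(o)=q_j$ and $|o|=j-2$.
\item Glue $d$ to the dart at distance $\ell+1$ on its left, or on its right, along the hole, and fill the resulting hole of perimeter $\ell$ with a disk $\mathfrak d$. We set $w(o)=w(\mathfrak d)$ and $|o|=-\ell-2$.
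\end{itemize}
Thus $|o|$ is the change of perimeter. If the move adds $f_j(o)$ faces of degree $j$ and $v(o)$ inner vertices, Euler's formula gives
\begin{equation}\label{eq:euler}
|o|=\sum_j(j-2)f_j(o)-2v(o).
\end{equation}
A pattern is \emph{simple} if it has a free dart and is obtained from one polygon by moves and by gluing new infinite polygons. Either it is finite with one hole, or it has $k\ge1$ infinite faces and $k$ infinite holes, which alternate in cyclic order.

\paragraph{Planar generating functions.}
Let $W_\ell$ be the total weight of disks of perimeter $\ell$. Let $W_{\ell,j}$ be the total weight of finite planar maps with two rooted external faces of degrees $\ell$ and $j$. We use two classical formulas: see~\cite{BDG,BG12} for the first and~\cite{BG14,Eyn} for the second.

\begin{prop}\label{prop:planar}
Fix nonnegative weights $\q$ and $t$ for which \eqref{eq:system} has a nonnegative solution, and let $(S,R)$ be the least one. Then
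\[
\sum_{\mathfrak d\text{ of perimeter }\ell}v(\mathfrak d)w(\mathfrak d)=t\,u_\ell,\qquad W_{\ell,j}=\sum_{k\ge1}k\,u_{\ell,k}u_{j,k}.
\]
\end{prop}

In particular $W_\ell\le tu_\ell\le tb^\ell$. We set
\[
\nu(k)=\sum_{o:\,|o|=k}w(o),\qquad \psi(x)=1-\sum_{k\in\mathbb Z}\nu(k)x^k ,
\]
so that $\nu(j-2)=q_j$ for $j\geq 1$ and $\nu(-\ell-2)=2W_\ell$ for $\ell\geq 0$.

\section{The Boltzmann weights}

In this section $\rho>0$. Then $a<1$, so $\mu$ charges $\{3,4,\dots,\infty\}$. We write $H_j=\Delta c_j$. Let $Y$ be the random walk with steps $1,0,-1$ of probabilities $\sqrt Re^\lambda,S,\sqrt Re^{-\lambda}$, so that $\P(Y_i=k)=e^{k\lambda}u_{i,k}$. Then $c_p$ is the expected number of visits to $0$ before time $p$. Hence $c$ is nondecreasing and subadditive, and $1\le c_p\le p$ for $p\geq1$. With $Q(y)=(1-Sy)^2-4Ry^2$, we have $Q(1)=\Delta^2$ and
\begin{equation}\label{eq:gf}
\sum_i u_iy^i=\frac1{\sqrt Q},\qquad \sum_j ju_{j-1}y^j=\frac{y(1-Sy)}{Q^{3/2}},\qquad \sum_j j\bar u_{j-1}y^j=\frac{2Ry^2}{Q^{3/2}} .
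\end{equation}

\begin{lem}\label{lem:exist}
For $\theta>0$, the system \eqref{eq:weights}--\eqref{eq:system} has a solution with $b<1$. These solutions can be chosen so that, as $\theta\downarrow0$, they have a limit point which solves the system for $\theta=0$.
\end{lem}

\begin{proof}
On $\{b<1\}$, consider
\[
\Phi=\rho\log\lambda+\sum_j\alpha_j\log H_j-\log H_2=\rho\log\frac\lambda\Delta-2\theta\log\Delta+\sum_j\alpha_j\log c_j-\log c_2 .
\]
We have $\Delta\le1$ and $\lambda/\Delta\ge\max(1,\lambda)/(1-S)$. So $\Delta$, $1-S$ and $R$ are bounded away from $0$ on sublevel sets, and $\Phi$ attains its minimum. Differentiating $\sum_jH_jy^j=\frac y{1-y}\sqrt{Q(1)/Q(y)}$ and using \eqref{eq:gf}, we get
\[
\Delta\,\partial_SH_j=-j\big((1-S)u_{j-1}+2\bar u_{j-1}\big),\qquad
\Delta\,\partial_RH_j=-j\Big(2u_{j-1}+\frac{1-S}R\bar u_{j-1}\Big).
\]
Moreover $\Delta\partial_S\lambda=-1$ and $\Delta\partial_R\lambda=-\frac{1-S}{2R}$. Let $E_1,E_2$ be the left sides minus the right sides in \eqref{eq:system}. Since $\rho/\lambda=4t/H_2$ and $\alpha_j/H_j=2q_j/(jH_2)$, we obtain
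\[
\tfrac12H_2\Delta\,\partial_S\Phi=(1-S)E_1+2E_2,\qquad \tfrac12H_2\Delta\,\partial_R\Phi=2E_1+\tfrac{1-S}RE_2 .
\]
The determinant of this linear system is $\Delta^2/R>0$, so $E_1=E_2=0$ at a minimizer with $S>0$. At a minimizer with $S=0$, we have $E_2=-2RE_1$ and $(1-4R)E_1\ge0$, while clearly $E_1\le0$. So again $E_1=E_2=0$.

As $\theta\downarrow0$, the minimum stays bounded, so $1-S$ and $R$ stay away from $0$. We pass to the limit in \eqref{eq:system} along a subsequence, using $q_j\le2\mu_j$.
\end{proof}

We fix a solution with $b<1$ if $\theta>0$, and such a limit point if $\theta=0$. Uniqueness is proved at the end of the paper. Put
\[
D(x)=1-\sum_jq_j\sum_{i=0}^{j-2}u_ix^{j-2-i}.
\]
Then $D(1)=1-\sum_jq_j(c_j-u_{j-1})=1-c_2(1-\mu_\infty)+S=c_2\mu_\infty$. It follows that $D>0$ on $[0,1)$.

\begin{lem}\label{lem:least}
For these weights $(\q,t)$, the pair $(S,R)$ is the least solution of \eqref{eq:system}.
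\end{lem}

\begin{proof}
This is a form of Miermont's criterion~\cite{Mie}. Let $F(S,R)$ be the right side of \eqref{eq:system}, with $(\q,t)$ fixed. Its Jacobian $J$ has rows $(\xi,\zeta/R)$ and $(\zeta,\xi)$, where $\xi=\sum q_j(j-1)u_{j-2}$ and $\zeta=\sum q_j(j-1)\bar u_{j-2}$. By \eqref{eq:gf}, we have $p(u_{p-1}+\bar u_{p-1}/\sqrt R)=\sum_{i<p}b^{p-1-i}u_i$. So $(\sqrt R,1)$ is a left eigenvector of $J$, with eigenvalue $1-D(b)\le1$.

Let $(S,R)-\delta$ be the least solution. Since $F$ has nonnegative coefficients, convexity gives $\delta\le J\delta$. If $\delta\ne0$, then $D(b)=0$ and every monomial of $F$ is affine on the segment joining the two solutions. In particular $\mu_\infty=0$, so $q_j>0$ for some $j\ge3$. The monomial $S^{j-1}$ forces $\delta_1=0$. If $j\ge4$, the monomial $R^{\lfloor j/2\rfloor}$ forces $\delta_2=0$. If $j=3$, the first equation gives $\delta_1\ge2q_3\delta_2$. In both cases $\delta=0$.
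\end{proof}

\begin{lem}\label{lem:harm}
With $c_p=0$ for $p\le0$, we have $\psi(1)=c_2\mu_\infty\Delta$ and
\begin{equation}\label{eq:harm}
c_p=\sum_k\nu(k)c_{p+k}+c_2\mu_\infty\qquad(p\ge1).
\end{equation}
If $b<1$, then $x\psi(x)=D(x)\sqrt{(x-S)^2-4R}$ on $[b,1]$, so $\psi(b)=0$ and $\psi>0$ on $(b,1)$.
\end{lem}

\begin{proof}
We follow~\cite[Section 3]{Budd}. Set $u_p=0$ for $p<0$. Deleting the root edge of a disk with a distinguished vertex gives $u_p=\sum_k\nu(k)u_{p+k}$ for $p\ge1$. Hence, for all $p\in\mathbb Z$,
\[
u_p-\sum_k\nu(k)u_{p+k}=\mathbf 1_{p=0}-\mathbf 1_{p\le0}\sum_jq_ju_{p+j-2}.
\]
Summing over all indices less than a given positive integer yields \eqref{eq:harm}. Multiplying by $x^{-p}$ and summing over $\mathbb Z$ yields the formula for $\psi$ on $(b,1]$, and it extends to $b$ by monotone convergence.

It remains to compute $\psi(1)$ when $b=1$. Then $c_p\to\infty$ and $c_{p+k}/c_p\to1$. Divide \eqref{eq:harm} by $c_p$. Fatou's lemma shows that $\nu$ is finite. Since $c_{p+k}/c_p\le1+c_k$ and $\sum_jq_jc_j\le c_2$, dominated convergence gives $\psi(1)=0$.
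\end{proof}

In particular $q_j\le1$ and $t\le1$. As $q_j\ge\mu_j/j$, the series $\sum_j\alpha_j\log q_j$ converges.

\begin{lem}\label{lem:content}
If $b<1$, let $\pi(o)=\int_b^1w(o)x^{|o|}\,x\,dx$ and $A=\int_b^1\psi(x)\,x\,dx$. Then
\[
\sum_of_j(o)\pi(o)=\frac{\alpha_jH_2}2,\qquad \sum_ov(o)\pi(o)=\frac{\rho H_2}2,\qquad A=\theta H_2 .
\]
In particular, $b=1$ when $\theta=0$.
\end{lem}

\begin{proof}
Substitute $x=S+2\sqrt R\cosh s$ with $0\le s\le\lambda$. Then $\sum_\ell u_{\ell,k}x^{-\ell-1}dx=e^{-ks}ds$ for $k\geq0$. By Proposition~\ref{prop:planar}, $\sum_ov(o)\pi(o)=2t\lambda=\rho H_2/2$.

The disks of perimeter $\ell$ satisfy $\sum f_j(\mathfrak d)w(\mathfrak d)=q_jW_{\ell,j}/j$. So the disk moves contribute $\frac{2q_j}j\sum_{k\ge1}u_{j,k}(1-e^{-k\lambda})$ to the first sum. The polygon contributes $\frac{q_j}j(1-b^j)=\frac{2q_j}j\sum_{k\ge1}u_{j,k}(\cosh k\lambda-1)$. The total is
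\[
\frac{2q_j}j\sum_{k\ge1}u_{j,k}\sinh k\lambda=\frac{q_j}j\,\E[\operatorname{sgn}Y_j]=\frac{q_j}jH_j=\frac{\alpha_jH_2}2,
\]
where we used $\E[\operatorname{sgn}Y_{i+1}-\operatorname{sgn}Y_i]=\Delta u_i$.

Finally, $\sum_o|o|\pi(o)=-\int_b^1x^2\psi'(x)dx=2A-\mu_\infty H_2$. By \eqref{eq:euler}, this sum also equals $H_2(1-\mu_\infty-a-\rho)=H_2(2\theta-\mu_\infty)$.
\end{proof}

\section{Counting maps}\label{sec:count}

The letter $C$ denotes constants that do not depend on $n$. A \emph{marked map} is a finite map of the model under study with a set of marked faces. Its weight is the product of $t$ over its vertices and of $q_{\deg f}$ over its unmarked faces.

\begin{prop}\label{prop:upper}
Let $(\q,t)$ be any weights, and let $x_-\in(0,1)$ be such that $W_\ell\le x_-^\ell$ for all $\ell$, $\psi\ge0$ on $[x_-,1]$ and $\psi>0$ on $(x_-,1)$. Put $A(x)=\int_{x_-}^xy\psi(y)dy$, and let $k_n=o(n)$. The total weight $Z_n$ of marked maps of genus $g=g_n$ with at most $2n$ edges and at most $k_n$ marked faces satisfies
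\[
Z_n\le(2g)!\,\big(\kappa/A(1)\big)^{2g}e^{o(n)}.
\]
\end{prop}

\begin{proof}
\emph{The exploration.} We build the map as a growing pattern, starting from its root face, whose weight is at most $1$. Equivalently, we delete its edges one by one, and the faces reached so far merge into holes. A connected component of what remains is \emph{trivial} if it is planar with one hole and no marked face. In each component, one hole is \emph{active} and the others are \emph{frozen}.

If the current component is trivial, we reveal it and pass to the most recently postponed component. We call this a step (E). Otherwise we delete the edge of a dart of its active hole, chosen by a fixed rule. There are five cases.
\begin{itemize}
\item[(F)] The other side of the edge is a new unmarked face.
\item[(F$'$)] The other side is a new marked face.
\item[(D)] The edge is a bridge and one of the two new components is trivial. We reveal it at once.
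\item[(T)] The edge is a bridge and neither new component is trivial. Both new holes are active. We continue with the left component and postpone the right one.
\item[(X)] The edge is not a bridge and has holes on both sides. Either it \emph{splits} the active hole, and we freeze the right piece, or it \emph{merges} a frozen hole into the active one.
\end{itemize}
Steps (F) and (D) are moves. Only splits change the total genus of the components, and they lower it by one. So there are $g$ splits, and also $g$ merges.

A step (E) is either the first step, or comes right after a merge or a step (F$'$). Call a split \emph{special} if the hole it freezes is absorbed by a merge which is immediately followed by (E). Let $k$ be the number of special splits and $K=k+k_n+1$. There are at most $K$ steps (E), and one fewer step (T) than steps (E). We call the steps (F$'$), (T), (E) and the special splits \emph{rare}.

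\emph{Cost of the rare steps.} We record the times and types of the at most $3K$ rare steps, among at most $2n+K$ steps. We record the degrees of the marked faces, whose sum is at most $4n$. We record the perimeters of the holes frozen by special splits. Each is at most one plus the perimeter of the disk revealed at the corresponding step (E), so their sum is at most $4n+k$.

For each step (T), we record the side of the component with fewer edges and the perimeter of its new hole. At most $2n/s$ steps (T) produce two components with at least $s$ edges each. So the $i$-th largest of these perimeters is at most $4n/i$, and their product is at most $\Pi=(Cn/K)^K$. There are at most $\Pi^2(\sum_{i\geq1} i^{-2})^{K}$ sequences of a given length at most $K$ with product at most $\Pi$. Altogether, the number of possible records is at most $(Cn/K)^{CK}$.

\emph{The other steps.} Fix the record. The map is then determined by the moves, the disks revealed at steps (E), and the dart glued at each of the $2g-k$ nonspecial steps (X). If $P$ is the current number of free darts, there are at most $\kappa P$ choices for such a dart. Let $\chi$ be the number of nonspecial steps (X) still to come, and set
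\[
U(\chi,P)=\chi!\min_{x_-\le x\le1}x^P\big(\kappa/A(x)\big)^\chi .
\]
If $\chi\ge1$, a minimizer $x$ is larger than $x_-$ and the derivative there is nonpositive. This means $PA(x)\le\chi x^2\psi(x)$. Bounding each term by its value at this $x$, we get
\[
\sum_ow(o)\,U(\chi,P+|o|)+\kappa P\,U(\chi-1,P-2)\le\big(1-\psi(x)+\psi(x)\big)U(\chi,P)=U(\chi,P).
\]
For $\chi=0$ the same holds without the second term. At a step (E) with a hole of perimeter $p$, we have $W_pU(\chi,P-p)\le U(\chi,P)$. Any other rare step lowers $P$ by at most $2$, so it multiplies $U$ by at most $x_-^{-2}$.

Since $U(0,0)=1$, backward induction bounds the total weight of the maps with a given record and root face by $C^K(2g-k)!\,(\kappa/A(1))^{2g-k}$. Using $A(1)\le\kappa$ and $(2g-k)!\le(2g)!/k!$, we obtain
\[
Z_n\le Cn\,(2g)!\,\big(\kappa/A(1)\big)^{2g}\sum_{k\le g}\frac{(Cn/K)^{CK}}{k!}.
\]
The terms with $k\le\eps n$ are at most $e^{C\eps\log(1/\eps)n}$ for large $n$, and the others are at most $C^n/\lceil\eps n\rceil!$. So the sum is $e^{o(n)}$.
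\end{proof}

\begin{prop}\label{prop:lower}
Assume \eqref{eq:hyp} and $\rho>0$. Then $\beta_{g_n}(\ff^n)\ge n^{2g_n}e^{\varphi n-o(n)}$.
\end{prop}

\begin{proof}
Suppose first that $\theta>0$. Fix a small $\eta>0$, and put $N=2(1-\eta)n/H_2$ and $\delta=\eta(1-a)/4$. Choose a large finite set $\mathcal O$ of moves, and then a fine partition of $[b,1]$ into intervals.

\emph{The construction.} We build a map in stages, one for each interval $I$, from right to left. At stage $I$ we perform, in any order,
\[
\Big\lfloor N\!\int_Iw(o)x^{|o|}\,x\,dx\Big\rfloor\text{ copies of each }o\in\mathcal O\qquad\text{and}\qquad\Big\lfloor N\!\int_I\psi(x)\,x\,dx\Big\rfloor\text{ long gluings}.
\]
Each operation takes place at a dart of the active hole, chosen by a fixed rule. A \emph{long gluing} pairs this dart with any free dart, respecting colours in the bipartite model, provided that this creates no hole of perimeter less than $\delta n$. The merged hole, or the left one after a split, becomes active.

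By Lemma~\ref{lem:content}, these stages use at most $(1-\eta)\rho n$ vertices and $(1-\eta)\alpha_jn$ faces of degree $j$, for finitely many $j$. Before the first stage, we glue all the other faces of $\ff^n$, by decreasing degree, along a fixed tree. This is our initial rooted pattern. Its perimeter is $2+\sum(\deg f-2)$, which equals $N\psi(1)+8\delta n$ up to an arbitrarily small multiple of $n$ if $\mathcal O$ is large.

We have $\sum_o|o|w(o)x^{|o|}-2\psi(x)=-(x^2\psi)'/x$. Hence, for $\mathcal O$ large and the partition fine, the number $P$ of free darts satisfies
\[
|P-Nx^2\psi(x)-8\delta n|\le\delta n\qquad\text{throughout stage $I$, for all }x\in I .
\]
So each long gluing of stage $I$ has at least $\kappa N\max_Ix^2\psi(x)$ choices. We may also assume that the moves of one stage have $\sum|o|\le\delta n/4$. As every stage contains a long gluing, all holes always have perimeter at least $\delta n/2$. Therefore all the moves are feasible, and for large $n$ they cannot be confused with long gluings or with each other.

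After the last stage there are $O(1)$ holes, which we merge in a fixed way. It remains to create $v'\ge\eta\rho n-o(n)$ vertices and a genus $g'$ with $2g'=2g_n-NA+O(1)=2\eta\theta n+o(n)$. By Euler's formula, the last hole has perimeter $2(v'+2g'-1)$. We fill it with any bipartite one-face map with $v'$ vertices and genus $g'$. There are at least $(2g')!/(g'+1)$ of these. Indeed, this is their number when $v'=2$~\cite{Boc}, and we can attach a pendant path. All our choices can be read off the final map.

\emph{The count.} Let $p_x$ be the probability measure that gives mass $w(o)x^{|o|}$ to each move $o$, and mass $\psi(x)$ to the symbol ``long gluing''. Its entropy is
\[
\operatorname{Ent}(p_x)=-\sum_op_x(o)\log w(o)+x\psi'(x)\log x-\psi(x)\log\psi(x).
\]
By Stirling's formula, concavity of the entropy and monotone convergence in $\mathcal O$, the logarithm of the number of orderings is at least $N\int_b^1\operatorname{Ent}(p_x)\,x\,dx-\eta n$ for $\mathcal O$ and $n$ large. The choices of darts add at least $N\int_b^1\psi\log(\kappa Nx^2\psi)\,x\,dx-o(n)$. Since $\int_b^1(x^2\psi)'\log x\,dx=-A$, Lemma~\ref{lem:content} shows that the two integral terms sum to
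\[
(1-\eta)n\Big(-\sum_j\alpha_j\log q_j-\rho\log t\Big)+NA\log\frac{\kappa N}e=(1-\eta)\varphi n+NA\log\big((1-\eta)n\big).
\]
The last hole contributes a factor at least $n^{2g'}e^{-C\eta\log(1/\eta)n}$. We conclude by letting $\eta\to0$.

Now let $\theta=0$. We use the stages associated with $(\mu,\theta')$ for a small $\theta'>0$, but omit the long gluings. This only increases the perimeter, and now $g'=g_n$. There were at most $2\theta'n$ long gluings among $O(n)$ operations, and $Nx^2\psi\le 2n$. So the logarithm of the number of orderings is at least $(1-\eta)\varphi(\theta')n-\eta n-C\theta'\log(1/\theta')n$. The last hole contributes $n^{2g_n}e^{-o(n)}$. Let $\theta'\to0$ along the sequence that defines our solution. Since $H_2\le1$, Fatou's lemma gives $\liminf\varphi(\theta')\ge\varphi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
In every map counted by $\beta_{g_n}(\ff^n)$, mark the faces whose degree $j$ satisfies $\mu_j=0$ or $j>L_n$, where $L_n\to\infty$ slowly. The number $k_n$ of marked faces is $o(n)$. All these maps have the same weight
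\[
w_n=\exp\Big(n\sum_j\alpha_j\log q_j+n\rho\log t+o(n)\Big),
\]
and $\beta_{g_n}(\ff^n)w_n\le Z_n$.

If $\theta>0$, Proposition~\ref{prop:upper} with $x_-=b$ and $A(1)=\theta H_2$ gives
\[
Z_n\le n^{2g_n}\exp\Big(2\theta n\log\frac{2\kappa}{eH_2}+o(n)\Big).
\]
If $\theta=0$, replace $t$ by $t'<t$. This strictly lowers the least solution $R$, hence $b$, and it makes $\psi(1)$ positive. So the proposition applies with $x_-$ close to $1$, and $Z_n\le(t/t')^{2n}n^{2g_n}e^{o(n)}$. We then let $t'\uparrow t$. In both cases the bound matches Proposition~\ref{prop:lower}. This proves the theorem for $\rho>0$, together with
\begin{equation}\label{eq:sharp}
\beta_{g_n}(\ff^n)\,w_n\ge Z_n\,e^{-o(n)} .
\end{equation}

Consider finally the bipartite model with $\rho=0$. For the upper bound, take $q_j=(1-\eps)\mu_j$, $x_-=\eps$ and $t$ small. The least solution has $S=0$ and $R\le t/\eps$, because $\bar u_{j-1}\le R$ when $S=0$ and $R\le\frac14$. So as $t\to0$, the function $\psi$ tends to $1-(1-\eps)\sum\mu_jx^{j-2}\geq\eps$ uniformly on $[\eps,1]$, and $A(1)$ tends to $\theta+O(\eps)$. There are $o(n)$ vertices, so Proposition~\ref{prop:upper} gives the upper bound as $\eps\to0$.

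For the lower bound with $\theta>0$, run the construction above with $q_j=\mu_j$, $t=b=0$, $H_2=1$ and no disk moves. The identities of Lemma~\ref{lem:content} and $\psi(1)=\mu_\infty$ are then immediate, and $v'\geq2$ is the total number of vertices. If $\theta=0$, then $\mu_2=1$ and $\varphi=0$. It suffices to glue all the faces along a tree and to fill the hole.
\end{proof}

\section{The spatial Markov property}\label{sec:markov}

From now on $\rho>0$. We call a probability measure $\Lambda$ on maps \emph{dominant} if
\[
\limsup_{n}\frac1n\log\P(\Lambda_n\in\mathcal U)=0
\]
for every neighbourhood $\mathcal U$ of $\Lambda$. By compactness, dominant measures exist, and a closed set containing none of them has exponentially small probability. To prove Theorem~\ref{thm:quenched}, it is therefore enough to show that only one measure is dominant.

Fix a dominant $\Lambda$, and let $M$ have law $\Lambda$. Since $\Lambda$ is a limit of empirical measures, $M$ is infinite, its root face degree has law $\mu$, and $\Lambda$ is invariant under moving the root by $\phi$ or $\iota$. So a property that holds a.s.\ at the root holds a.s.\ at every dart. In particular, patterns of weight zero a.s.\ do not occur.

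Two patterns have the \emph{same type} in each of the following cases:
\begin{itemize}
\item both are simple and finite, with the same perimeter;
\item both are simple, with the same positive number of infinite faces;
\item both are finite and planar with two holes, of the same two perimeters.
\end{itemize}

\begin{prop}\label{prop:markov}
For patterns $\m$ of positive weight, $\Lambda(\m\subset M)/w(\m)$ depends only on the type of $\m$.
\end{prop}

\begin{proof}
Let $\m,\m'$ have the same type, and put $y=\Lambda(\m\subset M)$ and $y'=\Lambda(\m'\subset M)$. By symmetry, it suffices to prove $y\,w(\m')\le y'w(\m)$ when $y>0$.

Identify the holes of $\m$ with those of $\m'$, dart by dart. We respect the cyclic order of infinite holes, and colours in the bipartite model. Truncate the infinite faces of both patterns to finite arcs, at corresponding places and at least $r$ darts away from the root and the glued darts. Call the results $\m_r$ and $\m'_r$. The events $\{\m_r\subset M\}$ are open and closed, and they decrease to $\{\m\subset M\}$ as $r\to\infty$.

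Consider an occurrence of $\m_r$ in a marked map, whose arcs lie in marked faces and whose finite faces are unmarked. We can replace it by $\m'_r$. The two are connected, planar and attached to the rest of the map in the same way. So the result is a map of the same model and genus, with the same number of marked faces. Only the degrees of the marked faces have changed outside the pattern, so the weight is multiplied by $w(\m')/w(\m)$.

Fix $0<\eta<y$, and mark faces as in the proof of Theorem~\ref{thm:count}. If $L_n$ grows slowly enough, the proportion of darts in faces of degree between $r$ and $L_n$ is at most $\sum_{r\le j<\infty}\mu_j+o(1)$. So we can choose $r$, and then a neighbourhood $\mathcal U$ of $\Lambda$, with the following property for large $n$. Every map in the set $\mathcal U_n$ of those with $\Lambda_n\in\mathcal U$ has at least $2n(y-\eta)$ replaceable occurrences of $\m_r$ avoiding its root, and at most $2n(y'+\eta)$ occurrences of $\m'_r$.

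Let $k=\lfloor\eps n\rfloor$ with $\eps$ small. In a map of $\mathcal U_n$, choose $k$ disjoint replaceable occurrences and replace them all. There are at least $(2n(y-\eta)-Ck)^k/k!$ ways to do so, where $C$ depends only on $\m_r$ and $\m'_r$. The new map is counted in $Z_n$ and has at most $2n(y'+\eta)+Ck$ occurrences of $\m'_r$. Hence it is obtained at most $(2n(y'+\eta)+Ck)^k/k!$ times. Therefore
\[
|\mathcal U_n|\,w_n\left(\frac{w(\m')}{w(\m)}\cdot\frac{2(y-\eta)-C\eps}{2(y'+\eta)+C\eps}\right)^k\le Z_n .
\]
By dominance and \eqref{eq:sharp}, $|\mathcal U_n|w_n\ge Z_ne^{-o(n)}$ along a subsequence. So the quantity in brackets is at most $1$. Let $\eps\to0$, then $\eta\to0$.
\end{proof}

\section{Identification of the limit}\label{sec:ident}

We first determine the topology of $M$. In the next three lemmas, cycles are simple cycles of the dart graph $G$, and disks and annuli are finite unions of finite faces of $G$. Two disjoint cycles are \emph{parallel} if they bound an annulus.

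\begin{lem}\label{lem:cut}
For every $\eps>0$, the probability that $G(M_{\ff^n,g_n})$ has $\lceil\eps n\rceil$ disjoint cycles whose union does not disconnect the surface is at most $C^nn^{-\eps n}$.
\end{lem}

\begin{proof}
The numbers $\epsilon_g(m)$ of one-face maps with $m$ edges and genus $g$ satisfy
\[
(m+1)\epsilon_g(m)=2(2m-1)\epsilon_g(m-1)+(m-1)(2m-1)(2m-3)\epsilon_{g-1}(m-2)
\]
by~\cite{HZ}, so $\epsilon_g(m)\le5^mm^{2g}$ by induction. Any map is a one-face map with noncrossing chords added in its face. So there are at most $C^nn^{2g}$ maps of genus $g$ with at most $6n$ edges.

Cut $G$ along $k=\lceil\eps n\rceil$ cycles as in the statement, and cap the boundaries. This gives a connected map of genus $g_n-k$ with at most $6n$ edges. To recover the original map, we specify $2k$ darts, a pairing of them, the types of the edges and the root. This leaves at most $C^nn^k$ choices. So there are at most $C^nn^{2g_n-k}$ such maps, and we conclude by Proposition~\ref{prop:lower}.
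\end{proof}

\begin{lem}\label{lem:tube}
Almost surely, for every $L$, each cycle of $G(M)$ is parallel to only finitely many cycles of length at most $L$.
\end{lem}

\begin{proof}
Fix $p,p'$, and consider the finite planar patterns with two holes of perimeters $p,p'$, rooted on the first hole. Their total weight is at most $t^{-p-p'}W_{p,p'}$, which is finite by Proposition~\ref{prop:planar}. By Proposition~\ref{prop:markov} and the Borel--Cantelli lemma, a.s.\ only finitely many of them occur at the root. The same then holds at every dart.

Suppose that a cycle is parallel to infinitely many cycles of length at most $L$. Infinitely many lie on the same side of it, and along a subsequence the annuli are nested. Their union is a half-infinite cylinder tiled by finite faces of $G$. Sending each dart to its origin turns each of these cycles into a homotopic closed walk of $M$ of length at most $L$. This walk contains a simple cycle of $M$ going around the cylinder. We thus find infinitely many disjoint such cycles of $M$. The regions between the first one and the others are infinitely many two-holed planar patterns occurring at the same dart, with perimeters at most $L$. This has probability zero.
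\end{proof}

\begin{lem}\label{lem:disk}
Almost surely, every cycle of $G(M)$ bounds a disk.
\end{lem}

\begin{proof}
Suppose first that some ball of $G(M)$ around the root has positive genus with positive probability. Then every map whose empirical measure is close to $\Lambda$ contains linearly many disjoint balls of positive genus. Taking one nonseparating cycle in each of them, we contradict Lemma~\ref{lem:cut} and dominance. So all balls are a.s.\ planar.

Now suppose that the lemma fails. By Lemma~\ref{lem:tube}, there are $L,r,\delta>0$ such that the following has probability more than $\delta$. The root lies on a cycle $\gamma$ of length at most $L$ that bounds no disk, and all cycles of length at most $L$ parallel to $\gamma$ stay within distance $r$ of the root.

Fix a large $B$. Weaken this property by considering only disks and annuli with at most $B$ edges, and add the requirement that the ball of radius $B+L$ is planar. The new event is open and closed, and has probability more than $\delta$. So in any map whose empirical measure is close enough to $\Lambda$, we can select $k\ge\delta'n$ darts satisfying it, at mutual distances larger than $r+2L$. Here $\delta'>0$ does not depend on $B$.

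Cut the surface along the $k$ corresponding cycles. At most $6n/B$ pieces have more than $B$ edges. Any other piece lies in a planar ball, so it has genus $0$ and its boundary cycles are distinct. It is neither a disk nor an annulus, so it has at least three boundaries. For $B\ge36/\delta'$, there are thus at most $2k/3+6n/B\le5k/6$ pieces. Reglue them along a spanning tree of their adjacency graph. At least $k/6$ cycles remain cut, and the surface is connected. This again contradicts Lemma~\ref{lem:cut}.
\end{proof}

We also need the following fact on random walks~\cite{Don}. Consider a step distribution on $\mathbb Z$ whose support generates $\mathbb Z$ and contains integers of both signs. For the walk killed on leaving $\{1,2,\dots\}$, any two nonnegative harmonic functions are proportional.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:quenched}]
\emph{The peeling equations.} Let $\m\subset M$ be a simple pattern and $d$ a free dart of $\m$. Either $\iota d$ belongs to a new face, finite or infinite, or it is a free dart of $\m$. In the second case, the edge $\{d,\iota d\}$ closes a cycle with the dart graph of $\m$, and this cycle bounds a disk by Lemma~\ref{lem:disk}. After gluing $d$ to $\iota d$, the hole on the side of this disk is contained in it. So this hole is finite, which forces $d$ and $\iota d$ to lie on the same hole of $\m$, and it is filled with a finite planar map. As $M$ is infinite, this happens on one side only. Therefore exactly one move, or the gluing of a new infinite face, extends $\m$ at $d$ to a simple pattern contained in $M$.

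Write $C_p$ and $C^{(k)}$ for the ratios of Proposition~\ref{prop:markov} for simple patterns with perimeter $p$ and with $k$ infinite faces. The number $C_p$ is defined when some such pattern has positive weight, and we set $C_p=0$ for $p\le0$. The law of the root face gives $C^{(1)}=\mu_\infty$, and $C_j=c_j/c_2$ whenever $\mu_j>0$. By the previous paragraph,
\[
C^{(k)}=(1-\psi(1))\,C^{(k)}+C^{(k+1)},\qquad C_p=\sum_i\nu(i)C_{p+i}+\mu_\infty\quad(p\geq1).
\]
By Lemma~\ref{lem:harm}, the first equation gives $C^{(k)}=\mu_\infty(\mu_\infty c_2\Delta)^{k-1}$, and $c_p/c_2$ solves the second. We now check that $C_p=c_p/c_2$.

If $\mu_\infty=0$, then $\nu$ is a probability measure charging $-2$ and a positive integer. Its support generates $\mathbb Z$, unless $\mu$ is carried by even integers, in which case it generates $2\mathbb Z$ and all perimeters are even. So $C$ and $c$ are proportional by~\cite{Don}, and the constant is fixed by any $j$ with $\mu_j>0$.

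If $\mu_\infty>0$, let $X$ be the walk with steps $\xi_i$ of law $\nu$, killed at each step with probability $\psi(1)$ and on leaving $\{1,2,\dots\}$. Let $\tau$ be its lifetime. Iterating the two equations gives $C_p\ge\mu_\infty\E_p[\tau]$, so $\E_p[\tau]<\infty$, and
\[
c_p=c_2\mu_\infty\E_p[\tau\wedge T]+\E_p[c_{X_T}\mathbf 1_{\tau>T}].
\]
On $\{\tau>T\}$, subadditivity gives $c_{X_T}\le c_p+\sum_{i\le\tau}c_{\xi_i}$. This bound is integrable by Wald's identity, since $\sum_i\nu(i)c_i\le c_2$. Letting $T\to\infty$, we find $c_p/c_2=\mu_\infty\E_p[\tau]\le C_p$. So $C-c/c_2$ is nonnegative and harmonic, and it vanishes at each $j$ with $\mu_j>0$. Hence it vanishes at every perimeter reachable from these.

\emph{Conclusion.} We have shown that $\Lambda$ satisfies \eqref{eq:law}. This determines the law of the exploration that always peels a free dart closest to the root. That exploration reveals all of $M$, so there is only one dominant measure. We define $\MM_{\mu,\theta}$ to have this law, which does not depend on the model. Theorem~\ref{thm:quenched} follows. So does the convergence in Theorem~\ref{thm:main}, because $M_{\ff^n,g_n}$ has law $\E[\Lambda_n]$.

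To see that degrees are finite, keep peeling the free dart that starts at the root vertex. If its hole is infinite or has perimeter $p\ge3$, this dart is glued to the preceding one with probability $t$ or $tc_{p-2}/c_p\ge t/3$, and the vertex becomes inner. If $p\le2$, two new faces of degree in $\{3,\dots,\infty\}$ bring us to the previous case, with probability bounded below. So the root vertex, and hence every vertex, a.s.\ has finite degree.

It remains to justify the uniqueness claimed in the introduction. The proof applies to any solution with $b<1$ if $\theta>0$, and to any limit point as in Lemma~\ref{lem:exist} if $\theta=0$. All of them therefore give the same law. This law determines the weights: a move $o$ has probability $w(o)$ in an infinite hole, and probability $w(o)c_{p+|o|}/c_p\to w(o)$ in a hole of perimeter $p\to\infty$. By Lemma~\ref{lem:least}, the weights determine $(S,R)$.
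\end{proof}

\end{document}
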